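\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\widetilde{\mathrm{GL}}^+(2,\mathbb{R})}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\tKu}{\widetilde{\mathcal{K}u}}
\newcommand{\hKu}{\widehat{\mathcal{K}u}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\cA}{\mathcal{A}}
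\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\rk}{rk}

\title[Stability manifolds for nodal and genus four Fano threefolds]{Stability manifolds of Kuznetsov components of nodal and genus four Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a factorial cubic threefold or quartic double solid with at worst nodes, or a smooth Gushel--Mukai threefold. We show that every non-trivial t-structure on the Kuznetsov component of $X$ is a tilt of the heart of a Serre-invariant stability condition, and deduce that the whole stability manifold is $\mathbb{C}\times\mathbb{H}$. In contrast, we prove that the rank two Kuznetsov component of a smooth prime Fano threefold of genus four has no stability conditions. This answers a question of Kuznetsov and Perry.
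\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The stability conditions on a triangulated category form a complex manifold \cite{Bri}. There are few categories for which this manifold is known in its entirety. The model case is a smooth projective curve of positive genus, where it is a single orbit of the group $\GL\cong\CC\times\mathbb{H}$ \cite{Bri,Mac}. For an elliptic curve, even the bounded t-structures are classified \cite{GKR}.

The Kuznetsov component $\Ku(X)$ of a smooth cubic threefold, quartic double solid or Gushel--Mukai threefold resembles the derived category of a curve. Stability conditions on it were constructed in \cite{BLMS} and shown to be Serre-invariant in \cite{PY,PR}, and the Serre-invariant ones form a single $\GL$-orbit \cite{FP,JLLZ}. Fan, Liu and Ma \cite{FLM} proved that this orbit consists of the stability conditions of homological dimension at most $2$, and that it is a connected component of $\Stab(\Ku(X))$; see also \cite[Corollary 3.8]{LLPZ}. They conjectured that there are no other stability conditions.

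Two neighboring situations lie outside the reach of their criterion. The first is that of singular threefolds, whose Kuznetsov components were recently equipped with stability conditions by Liu and Mao \cite{LM}; see also \cite{Vil} for cubics with one node. Here every heart has infinite homological dimension. The second is that of a prime Fano threefold $Y$ of genus $4$, which we take to be a smooth intersection of a smooth quadric and a cubic in $\PP^5$. A spinor bundle $\cS$ on the quadric gives a semiorthogonal decomposition
\[
\Db(Y)=\langle \cA_Y,\cS|_Y,\oh_Y\rangle ,
\]
and the numerical Grothendieck group of $\cA_Y$ again has rank two. This is the case left open by \cite{BLMS}. Kuznetsov and Perry \cite[Section 1.4]{KP21} showed that $\cA_Y$ has no Serre-invariant stability condition, and asked whether it has any stability condition at all.

Our first theorem extends the main theorem of \cite{FLM} to nodal threefolds and to arbitrary t-structures, with no hypothesis on the homological dimension.

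\begin{theorem}[Theorems \ref{thm-t} and \ref{thm-stab}]\label{intro-1}
Let $X$ be a factorial cubic threefold or quartic double solid with at worst nodes, or a smooth Gushel--Mukai threefold. Put $c=\frac13$ if $X$ is a cubic and $c=\frac12$ otherwise. There is a Serre-invariant stability condition $\sigma_0$ on $\Ku(X)$, with slicing $\cP$, such that:
\begin{enumerate}
\item for every t-structure $(\cU,\cV)$ on $\Ku(X)$ with $\cU,\cV\neq0$, there is $\theta\in\RR$ with
\[
\cP(>\theta+c)\subset\cU\subset\cP(\geq\theta);
\]
\item $\Stab(\Ku(X))=\sigma_0\cdot\GL\cong\CC\times\mathbb{H}$.
\end{enumerate}
\end{theorem}

By (1), every non-trivial t-structure is bounded and is a tilt of a Serre-invariant heart. The smooth case of (2) gives \cite[Conjecture 5.10]{FLM}.

Our second theorem answers the question of Kuznetsov and Perry. It also shows that the stability conditions of Theorem \ref{intro-1} disappear when the nodes are resolved.

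\begin{theorem}[Corollary \ref{cor-empty}]\label{intro-2}
The following smooth and proper categories have no stability conditions:
\begin{enumerate}
\item the category $\cA_Y$, for every smooth prime Fano threefold $Y$ of genus $4$ lying on a smooth quadric;
\item the crepant categorical resolution $\tKu(X)$ of Section \ref{subsec-res}, for every singular $X$ as in Theorem \ref{intro-1}.
\end{enumerate}
\end{theorem}

The two theorems are linked by the fact that $\cA_Y$ resolves the Kuznetsov component of a nodal cubic fivefold. Both follow from one inequality (Proposition \ref{prop-morse}), which bounds $\Ext^1(E,F)$ from below, for arbitrary objects $E$ and $F$, by Euler characteristics of their Harder--Narasimhan factors. Its starting point is the survival of $\Ext^1$-terms in a spectral sequence. This idea goes back to Mukai's lemma, and is used in \cite{HMS} and \cite[Section 4]{FLM}. On a nodal variety the $\Ext$-groups are unbounded and these terms need not survive. We control the loss by studying filtered $\ZZ/2$-graded complexes attached to the nodes.

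We do not treat nodal Gushel--Mukai threefolds, worse singularities, or the rank three components $\oh^\perp$ of prime Fano threefolds of index one.

\subsection*{Notation and conventions}
\begin{itemize}
\item We work over $\CC$. Categories and functors carry their natural dg enhancements, and geometric functors are derived.
\item A t-structure is a pair $(\cU,\cV)$, where $\cU$ is the aisle and $\cV=\cU^\perp$. Its heart is $\cU\cap\cV[1]$.
\item For a complex $C$ we write $h^k(C)=\dim H^k(C)$ and $\chi^{\leq N}(C)=\sum_{k\leq N}(-1)^kh^k(C)$. We put $\hom=\dim\Hom$, and $s_+=\max(s,0)$ for $s\in\RR$.
\end{itemize}

\subsection*{Plan of the paper}
Section \ref{sec-ku} introduces the categories and relates genus four to cubic fivefolds. Section \ref{sec-stab} provides the stability condition $\sigma_0$. Section \ref{sec-pre} contains the main inequality, and Section \ref{sec-main} the proofs of the two theorems.

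\section{Kuznetsov components}\label{sec-ku}

From now on, $X$ is one of the following varieties, and $d$ is the indicated number.
\begin{itemize}
\item[(a)] A factorial cubic threefold with at worst nodes; $d=\frac53$.
\item[(b)] A factorial quartic double solid with at worst nodes; $d=2$.
\item[(c)] A cubic fivefold $\{x_0q+f=0\}\subset\PP^6$, where $q$ and $f$ are forms in $x_1,\dots,x_6$ such that $\{q=0\}\subset\PP^5$ is a smooth quadric and $Y=\{q=f=0\}$ is a smooth threefold; $d=\frac73$.
\item[(d)] A smooth Gushel--Mukai threefold; $d=2$.
\end{itemize}
We put $c=(d-1)/2$, so that $0<c<1$ and $d-2<c$. In case (c), the only singularity is a node at $[1:0:\dots:0]$.

In cases (a)--(c), let $n=\dim X$, write $\omega_X=\oh_X(-r)$, and define
\[
\Ku(X)=\langle\oh_X,\dots,\oh_X(r-1)\rangle^\perp\subset\Db(X).
\]
By Serre duality, $\Ku(X)\otimes\oh_X(1)$ and $\Ku(X)$ are the two orthogonals of $\oh_X$ in $\langle\oh_X(1),\dots,\oh_X(r-1)\rangle^\perp$. Hence the rotation functor $\bO_X=\mathbf{L}_{\oh_X}\circ(-\otimes\oh_X(1))$ is an autoequivalence of $\Ku(X)$. In case (d), $\Ku(X)$ is the right orthogonal of $\oh_X$ and the dual tautological bundle.

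\subsection{Categorical resolutions}\label{subsec-res}

In cases (a)--(c), let $\pi\colon\tX\to X$ be the blow-up of the $m\geq0$ nodes. The exceptional divisors $Q_1,\dots,Q_m$ are smooth quadrics of even dimension. On each of them choose one of the two spinor bundles $\cS_\nu$, normalized so that $\cS_\nu(-k)$ is acyclic for $0\leq k\leq n-2$. Set
\[
\cR=\{G\in\Db(\tX): G|_{Q_\nu}\in\langle\cS_\nu,\oh_{Q_\nu}\rangle\text{ for all }\nu\}.
\]

\begin{theorem}[{\cite[Theorem 5.8]{KS}, see also \cite{Cat}}]\label{thm-KS}
The subcategory $\cR$ is admissible, and $\cR^\perp$ is generated by an exceptional collection formed by the sheaves $\cS_\nu(-1)$ and $\oh_{Q_\nu}(-k)$, $1\leq k\leq n-2$. The functor $\pi_*\colon\cR\to\Db(X)$ is a Verdier localization. Its kernel $\cN$ is the triangulated subcategory generated by objects $K_1,\dots,K_m$, where $K_\nu$ is supported on $Q_\nu$ and satisfies
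\[
\RHom(K_\nu,K_\nu)=\CC\oplus\CC[-3],\qquad S_\cR(K_\nu)\cong K_\nu[3].
\]
\end{theorem}

The references state this for one node; the construction is carried out at each exceptional divisor separately. We define
\[
\tKu(X)=\{G\in\cR:\pi_*G\in\Ku(X)\}.
\]
This is the right orthogonal in $\cR$ of $\pi^*\oh_X,\dots,\pi^*\oh_X(r-1)$. It contains $\cN$, and $\Ku(X)\simeq\tKu(X)/\cN$. Its Serre functor $\widetilde S$ sends $K_\nu$ to $K_\nu[3]$, so it induces an autoequivalence $S$ of $\Ku(X)$. For smooth $X$, including case (d), we have $m=0$ and $\tKu(X)=\Ku(X)$, and $S$ is the usual Serre functor.

\subsection{Prime Fano threefolds of genus four}

The following statement and its proof are modeled on Kuznetsov's treatment of nodal cubic fourfolds \cite[Theorem 5.2]{Kuz}.

\begin{proposition}\label{prop-genus4}
In case (c), there is an equivalence $\tKu(X)\simeq\cA_Y$.
\end{proposition}

\begin{proof}
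Projection from the node identifies $\tX$ with the blow-up $p\colon\tX\to\PP^5$ of $Y$, and maps $Q=Q_1$ isomorphically onto $\{q=0\}$. We take $\cS_1=\cS$. Let $j\colon D\to\tX$ be the exceptional divisor of $p$, and $h$ the pullback of the hyperplane class of $\PP^5$. Then
\[
D=2h-Q,\qquad \pi^*\oh_X(1)=\oh(h+Q),\qquad \omega_{\tX}=\oh(-4h-Q),
\]
and both $\oh(h)$ and $\oh(-Q)$ restrict to $\oh_Q(1)$.

The category $\tKu(X)$ is equivalent to the quotient of $\Db(\tX)$ by the admissible subcategory generated by $\cR^\perp$ and the $\pi^*\oh_X(k)$, $0\leq k\leq3$. Twisting by $\oh(-3Q)$, we get $\tKu(X)\simeq\cB^\perp$, where $\cB$ is generated by
\[
\oh_Q,\quad \oh_Q(1),\quad \oh_Q(2),\quad \cS(2),\quad \oh(kh+(k-3)Q)\quad(0\leq k\leq 3).
\]
The exact sequence $0\to\cS\to\oh_Q^{4}\to\oh_Q(1)^{4}\to\cS(2)\to0$ allows us to replace $\cS(2)$ by $\cS$. Moreover, the cokernel of $\oh(kh+(l-1)Q)\to\oh(kh+lQ)$ is $\oh_Q(k-l)$. So $\cB$ is also generated by $\cS$, $\oh(-Q)$ and the six line bundles
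\[
\oh,\quad \oh(h),\quad \oh(2h),\quad \oh(3h),\quad \oh(2h+Q),\quad \oh(3h+Q).
\]
Let $\cY$ be the right orthogonal of these six. By Serre duality,
\[
\Db(\tX)=\langle\oh(-2h),\oh(-h),\cY,\oh,\oh(h),\oh(2h),\oh(3h)\rangle .
\]
Thus $\cY\simeq\Db(\tX)/p^*\Db(\PP^5)$. Orlov's blow-up formula identifies this quotient with $\Db(Y)$, an object $F\in\Db(Y)$ corresponding to $(j_*p|_D^*F)(-Q)$.

The sheaves $\cS(-k)$ for $0\leq k\leq3$ and $\oh_Q(-k)$ for $1\leq k\leq 3$ are acyclic. It follows that $\cS$ and $\oh(-Q)$ lie in $\cY$. The exact sequences
\begin{gather*}
0\to\oh(-2h)\to\oh(-Q)\to\oh_D(-Q)\to0,\\
0\to (j_*p|_D^*\cS|_Y)(-Q)\to p^*p_*\cS\to\cS\to0
\end{gather*}
show that $\oh(-Q)$ corresponds to $\oh_Y$, and $\cS$ to $\cS|_Y[1]$. Hence $\cB^\perp\simeq\langle\cS|_Y,\oh_Y\rangle^\perp=\cA_Y$.
\end{proof}

\subsection{The lattice and the Serre functor}

Let $\Lambda$ be the numerical Grothendieck group of $\tKu(X)$, with its Euler form $\chi$.

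\begin{lemma}\label{lem-lattice}
\leavevmode
\begin{enumerate}
\item The lattice $\Lambda$ has rank two, and the quadratic form $\chi(v,v)$ is negative definite.
\item Objects of $\cN$ have class zero in $\Lambda$. The lattice $\Lambda$ is the quotient of $\mathrm K(\Ku(X))$ by the classes $v$ such that $\chi(P,v)=0$ for all perfect $P\in\Ku(X)$.
\item In cases (a)--(c), we have $S(E)\cong\bO_X^{-r}(E)[n]$ for all $E\in\Ku(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On smooth members of the four families, (1) is known; see \cite[Section 2]{FLM} and \cite{Liu}. This settles case (d). In cases (a) and (b), factoriality implies that $\tX$ has Picard rank $m+1$, so its numerical Grothendieck group has rank $2m+4$. We have removed $2m+2$ exceptional objects, so $\rk\Lambda=2$. In case (c), the rank is two by Proposition \ref{prop-genus4}.

Let $P_k\in\Ku(X)$ be the projection of $\oh_X(k)$. It is perfect, and the numbers $\chi(\pi^*P_k,\pi^*P_l)=\chi(P_k,P_l)$ depend only on the Hilbert polynomial of $X$. On a smooth member the $P_k$ span the lattice over $\QQ$. So the $\pi^*P_k$ span a negative definite space of rank two, which must be $\Lambda_\QQ$. This proves (1), and (2) follows by adjunction.

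For $G\in\cR$, the cone of $S_\cR(G)\to G\otimes\omega_{\tX}[n]$ lies in $\cR^\perp$, which is killed by $\pi_*$. We have $\omega_{\tX}=\pi^*\omega_X((n-2)\sum Q_\nu)$, and $G|_{Q_\nu}(-k)$ is acyclic for $1\leq k\leq n-2$. Hence $\pi_*S_\cR(G)\cong\pi_*G\otimes\omega_X[n]$. Now $\widetilde S^{-1}$ is $S_\cR^{-1}$ followed by the left mutation through $\pi^*\oh_X,\dots,\pi^*\oh_X(r-1)$, and this mutation commutes with $\pi_*$. This gives (3).
\end{proof}

For $E,F\in\Ku(X)$, the symbol $\chi(E,F)$ denotes the pairing of their classes in $\Lambda$. It is defined even if $\RHom(E,F)$ is unbounded.

\section{Bridgeland stability conditions}\label{sec-stab}

\subsection{The stability manifold}

Following \cite{Bri}, a \emph{stability condition} on $\Ku(X)$ or $\tKu(X)$ consists of a slicing $\cP$ and a homomorphism $Z\colon\Lambda\to\CC$ such that $Z(E)\in\RR_{>0}e^{i\pi\phi}$ for $0\neq E\in\cP(\phi)$. We also require the support property: for a norm on $\Lambda_\RR$, the ratio $\|[E]\|/|Z(E)|$ is bounded on semistable objects. The \emph{phases} of an object are those of its Harder--Narasimhan (HN) factors. We write $\cP(>\theta)$ for the category of objects whose phases all exceed $\theta$, and similarly for other inequalities and for intervals.

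The manifold $\Stab$ of stability conditions has commuting actions of $\GL$ and of $S$. A stability condition $\sigma$ on $\Ku(X)$ is \emph{Serre-invariant} if $S\cdot\sigma\in\sigma\cdot\GL$. We say that an autoequivalence $\Theta$ \emph{rotates $\sigma$ by} $\delta$ if $\Theta\cP(\phi)=\cP(\phi+\delta)$ for all $\phi$ and $Z\circ\Theta=e^{i\pi\delta}Z$.

\subsection{Serre-invariant stability conditions on Kuznetsov components}

We use the following result; for cubics and quartics see also \cite{Wu}.

\begin{theorem}[{\cite[Theorem 1.2]{ALT}}]\label{thm-ALT}
The Kuznetsov component of a smooth Fano hypersurface $M$ of degree $e\geq2$ has a numerical stability condition which $\bO_M$ rotates by $2/e$.
\end{theorem}

We pass to a singular hyperplane section by Polishchuk's method of inducing t-structures \cite[Section 2.1]{Pol}. Restriction to smooth hyperplane sections is used in \cite{ALT}.

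\begin{proposition}\label{prop-sigma0}
There is a stability condition $\sigma_0=(\cP,Z)$ on $\Ku(X)$ such that $Z\colon\Lambda_\RR\to\CC$ is an isomorphism, $S$ rotates $\sigma_0$ by $d$, and
\begin{equation}\label{eq-chi}
\chi(E,F)=|Z(E)|\,|Z(F)|\,\sin\pi(t-c)\qquad\text{for }E\in\cP(\phi),\ F\in\cP(\phi+t).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} In cases (a)--(c), the singularities of $X$ are isolated. By Bertini's theorem, $X$ is a hyperplane section $i\colon X\to M$ of a smooth cubic or of a smooth quartic double fourfold. We claim that $\Ku(M)=\langle\oh_M,\dots,\oh_M(r)\rangle^\perp$ has a numerical stability condition $(\cP_M,Z_M)$ which $\bO_M$ rotates by $\delta$, where $\delta=\frac23$ for cubics and $\delta=\frac12$ in case (b).

For cubics this is Theorem \ref{thm-ALT}. In case (b), let $B\subset\PP^4$ be the branch quartic of $M$. By \cite[Section 7]{KP17}, we have $\bO_M^4\cong[2]$ and $\Ku(M)\simeq\Ku(B)^{\ZZ/2}$, where the generator acts by $\bO_B^2[-1]$. This generator fixes the stability condition of Theorem \ref{thm-ALT} on $\Ku(B)$, which therefore induces one on $\Ku(M)$ through the forgetful functor \cite{MMS,Pol}. The forgetful functor commutes with Serre functors, and $S_{\Ku(B)}=\bO_B^{-1}[3]$ rotates by $\frac52$. So $S_{\Ku(M)}=\bO_M^{-3}[4]\cong\bO_M[2]$ also rotates by $\frac52$, as required.

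\textbf{Step 2.} Let $\hKu(M)$ and $\hKu(X)$ be defined by the same orthogonality conditions in the unbounded quasi-coherent derived categories. The triangle
\begin{equation}\label{eq-div}
F(-1)\to F\to i_*i^*F
\end{equation}
shows that $i^*$ maps $\hKu(M)$ to $\hKu(X)$. For $G\in\hKu(X)$, the object $i_*G$ lies in $\langle\oh_M(-1),\hKu(M)\rangle$. So the right adjoint $\Phi$ of $i^*\colon\hKu(M)\to\hKu(X)$ fits into a triangle
\[
\Phi(G)\to i_*G\to W\otimes\oh_M(-1),
\]
where $W$ is a complex of vector spaces. The functor $\Phi$ commutes with direct sums and maps $\Ku(X)$ to $\Ku(M)$. Conversely, if $\Phi(G)\in\Ku(M)$, then restriction to $M\setminus X$ shows that $W$ has finite-dimensional cohomology, so $G\in\Ku(X)$. In the same way, $\Phi(G)=0$ implies $G=0$.

Projecting \eqref{eq-div} to $\Ku(M)$ gives a triangle $\bO_M^{-1}F\to F\to\Phi i^*F$. As $\delta<1$, the functor $\Phi i^*$ preserves each $\cP_M(>\phi)$. Consider the t-structures on $\hKu(M)$ and $\hKu(X)$ generated by the compact objects in $\cP_M(>\phi)$ and in $i^*\cP_M(>\phi)$, respectively \cite[Theorem A.1]{AJS}. We have just seen that $\Phi$ respects their aisles, and it respects their coaisles by adjunction. Hence $\Phi$ commutes with truncations, and the truncations of an object of $\Ku(X)$ lie in $\Ku(X)$.

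Since $\Phi$ kills no non-zero object, $G$ belongs to the aisle or to the coaisle exactly when $\Phi(G)$ does. Truncating successively at the phases of $\Phi(G)$, we see that
\[
\cP(\phi)=\{G\in\Ku(X):\Phi(G)\in\cP_M(\phi)\}
\]
is a slicing. The central charge $Z=Z_M\circ\Phi$ is a linear combination of functionals $\chi(i^*F,-)$, so it factors through $\Lambda$.

For $F\in\Ku(M)$ we have $H^*(M,F(1))=H^*(X,i^*F(1))$. This gives $i^*\bO_M\cong\bO_Xi^*$, and by adjunction $\Phi\bO_X\cong\bO_M\Phi$. Thus $\bO_X$ rotates $(\cP,Z)$ by $\delta$, and $S$ rotates it by $n-r\delta=d$, by Lemma \ref{lem-lattice}. As $\delta\notin\ZZ$, the map $Z\colon\Lambda_\RR\to\CC$ is surjective, hence an isomorphism. The support property follows.

In case (d), a stability condition which $S$ rotates by $2$, with $Z$ an isomorphism, is provided by \cite{BLMS} and \cite[Theorem 1.1]{PR}; see \cite[Lemma 3.9 and Corollary 5.4]{FLM}.

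\textbf{Step 3.} Identify $\Lambda_\RR$ with $\CC$ by $Z$. Serre duality reads $\chi(v,w)=\chi(w,e^{i\pi d}v)$. If $d\neq2$, this forces $\chi(v,w)=\kappa\Re(e^{-i\pi d/2}\bar vw)$ with $\kappa\in\RR$. Negative definiteness gives $\kappa>0$, and we obtain \eqref{eq-chi} by rescaling $Z$. If $d=2$, then $\chi$ is symmetric and negative definite. Acting by $\GL$, we can arrange that $\chi(v,w)=-\Re(\bar vw)$, which is \eqref{eq-chi}. The functor $S$ still rotates the result by $2$.
\end{proof}

We fix $\sigma_0$ for the rest of the paper. Unless stated otherwise, phases and HN factors refer to $\sigma_0$.

\section{Preliminary results}\label{sec-pre}

\subsection{The contribution of the nodes}

Let $A_\nu=\RHom(K_\nu,K_\nu)$. This dg algebra is formal, and its Koszul dual is $R=\CC[u]$ with $\deg u=-2$; see \cite{KYZ}. The functor $\RHom_{A_\nu}(\CC,-)$ identifies $A_\nu$-modules with finite-dimensional cohomology with $\Perf(R)$. Under this identification, perfect $A_\nu$-modules correspond to torsion $R$-modules. Define
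\[
L_\nu\colon\tKu(X)\to\Perf(R),\qquad L_\nu(G)=\RHom_{A_\nu}(\CC,\RHom(K_\nu,G)).
\]
The cohomology of $L_\nu(K_\mu)$ is one-dimensional for $\mu=\nu$, and zero otherwise. So inverting $u$ gives functors
\[
V_\nu\colon\Ku(X)\to\Perf(\CC[u^{\pm1}]).
\]
We regard their values as $\ZZ/2$-graded complexes of vector spaces. Since $\chi(K_\nu,-)=0$, the spaces $H^0(V_\nu E)$ and $H^1(V_\nu E)$ have the same dimension, which we call $n_\nu(E)$. Put
\[
T(E,F)=\bigoplus_\nu\RHom_{\CC[u^{\pm1}]}(V_\nu E,V_\nu F).
\]
We call $G\in\tKu(X)$ \emph{free} if every $H^*L_\nu(G)$ is a free $R$-module.

\begin{lemma}\label{lem-node}
\leavevmode
\begin{enumerate}
\item Every object of $\tKu(X)$ is the direct sum of a free object and an object of $\cN$.
\item For free objects $\tE,\tF$ with images $E,F\in\Ku(X)$, there is a long exact sequence
\[
\cdots\to\Ext^k(\tE,\tF)\to\Ext^k(E,F)\to J^k\to\Ext^{k+1}(\tE,\tF)\to\cdots,
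\]
where $J^k=H^kT(E,F)\big/\bigoplus_\nu\Hom^k_R(H^*L_\nu\tE,H^*L_\nu\tF)$.
\item For $E,F\in\Ku(X)$, there is an exact triangle
\[
\RHom(F,SE)^\vee\to\RHom(E,F)\to T(E,F).
\]
\item For even $N\gg0$, we have $\chi^{\leq N}(\RHom(E,F))=\chi(E,F)+\sum_\nu n_\nu(E)n_\nu(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tE,\tF\in\tKu(X)$, consider the map
\begin{equation}\label{eq-L}
\RHom(\tE,\tF)\to\bigoplus_\nu\RHom_{A_\nu}\bigl(\RHom(K_\nu,\tE),\RHom(K_\nu,\tF)\bigr).
\end{equation}
Its target is $\bigoplus_\nu\RHom_R(L_\nu\tE,L_\nu\tF)$. It is a quasi-isomorphism for $\tE=K_\mu$, and also for $\tF=K_\mu$ by Serre duality. So it is one whenever $\tE$ or $\tF$ lies in $\cN$. A perfect $R$-module is the sum of a free module and a torsion module. The torsion summand comes from $\cN$, and its inclusion and projection lift through \eqref{eq-L}. This proves (1).

By the description of morphisms in a dg quotient \cite{Dri}, $\RHom(E,F)$ is the cone of the composition map
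\begin{equation}\label{eq-quot}
\bigoplus_\nu\RHom(K_\nu,\tF)\otimes_{A_\nu}\RHom(\tE,K_\nu)\to\RHom(\tE,\tF).
\end{equation}
The same description applies to $\Perf(\CC[u^{\pm1}])$, the quotient of $\Perf(R)$ by the torsion modules. By the previous paragraph, the first term is the same in both cases. Hence the square
\[
\begin{array}{ccc}
\RHom(\tE,\tF)&\longrightarrow&\RHom(E,F)\\
\downarrow&&\downarrow\\
\bigoplus_\nu\RHom_R(L_\nu\tE,L_\nu\tF)&\longrightarrow&T(E,F)
\end{array}
\]
is homotopy cartesian. For free objects the bottom arrow is injective on cohomology, which gives (2). By Serre duality and $\widetilde SK_\nu\cong K_\nu[3]$, the dual of \eqref{eq-L} is the map \eqref{eq-quot} for the pair $(\tF,\widetilde S\tE)$. So both vertical arrows have fiber $\RHom(F,SE)^\vee$, which gives (3).

For (4), take free lifts, and homogeneous bases of $H^*L_\nu\tE$ and $H^*L_\nu\tF$, of degrees $e_a$ and $f_b$. Put $g=f_b-e_a$. The pair $(a,b)$ contributes one dimension to each of $J^{g+2},J^{g+4},\dots$. Its contribution to $\sum_{k\leq N}(-1)^k\dim J^k$ is therefore $(-1)^g(N-g)/2$, plus $\frac12$ if $g$ is odd. The first terms sum to zero, because $\sum_a(-1)^{e_a}=\sum_b(-1)^{f_b}=0$. There are $2n_\nu(E)n_\nu(F)$ pairs with $g$ odd, so (4) follows from (2).
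\end{proof}

\subsection{Balanced complexes}

A \emph{balanced complex} is a finite-dimensional $\ZZ/2$-graded space $V=\bigoplus_{\phi\in\RR}V_\phi$ with $\dim V_\phi^0=\dim V_\phi^1$ for all $\phi$, together with an odd differential $\partial$ such that $\partial V_\phi\subset V_{>\phi}$. Its cohomology is filtered by the images of the $H^*(V_{\geq\phi})$. A \emph{cohomology basis} $\Sigma$ is a homogeneous basis of $H^*(V)$ adapted to this filtration. Each $a\in\Sigma$ has a phase $\phi(a)$, and a sign $\eps(a)=\pm1$ given by its parity. The number of elements with given phase and sign does not depend on $\Sigma$, and $\sum_{a\in\Sigma}\eps(a)=0$.

Let $V,V'$ be balanced complexes and $x\in\RR$. Let $T_x$ be the complex of linear maps sending $V_{\geq\phi}$ to $V'_{\geq\phi+x}$ for all $\phi$. Its even and odd parts both have dimension $2N_x$, where
\[
N_x=\sum_{\psi-\phi\geq x}\dim V_\phi^0\cdot\dim (V'_\psi)^0 .
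\]
For $k\in\{0,1\}$, we define
\[
\rho_k(x)=N_x-\rk(\partial|_{T_x^k})=\dim\ker(\partial|_{T_x^k})-N_x.
\]
Then $h^0(T_x)=h^1(T_x)=\rho_0(x)+\rho_1(x)$.

\begin{lemma}\label{lem-rho}
Let $\Sigma,\Sigma'$ be cohomology bases of $V,V'$. For $a\in\Sigma$ and $b\in\Sigma'$, write $a\prec b$ if $\phi(b)-\phi(a)\geq x$, and put $w_{ab}=(-1)^k\eps(a)\eps(b)$. Then
\[
2\rho_k(x)\geq\#\{a\prec b: w_{ab}=-1\}+\sum_a\Bigl(\sum_{b:\,a\prec b}w_{ab}\Bigr)_++\sum_b\Bigl(\sum_{a:\,a\prec b}w_{ab}\Bigr)_+ .
\]
In particular, $\rho_k(x)\geq0$.
\end{lemma}

\begin{proof}
Changing the parity of $V'$, we may assume $k=0$. By the normal form for filtered complexes \cite{Bar}, $V$ has a homogeneous basis, adapted to the filtration, which consists of cycles representing a cohomology basis and of pairs $(a,a')$ with $\partial a=a'$. We identify the former with $\Sigma$, and use $\phi$, $\eps$ and $\prec$ for all basis vectors.

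For a basis vector $a$, put $W_a=V'_{\geq\phi(a)+x}$. Let $y_a=\dim W_a^0=\dim W_a^1$ and $h_a=h^0(W_a)=h^1(W_a)$. Then $2N_x=\sum_ay_a$. The spaces of even and odd cycles in $W_a$ have dimensions $\frac12(y_a+h_a\pm s_a)$, for a number $s_a$ which depends only on $\phi(a)$.

We count the even cycles in $T_x$. An element $a\in\Sigma$ can be sent to any cycle of $W_a$ of its own parity. This contributes
\[
\tfrac12\bigl(y_a+h_a+\eps(a)s_a\bigr).
\]
For a pair $(a,a')$, the image of $a$ is any vector of $W_a$ of the same parity with boundary in $W_{a'}$, and it determines the image of $a'$. Let $\lambda_a\colon H^j(W_{a'})\to H^j(W_a)$ be the natural map, where $j$ is the parity of $a'$. In the parity of $a$, the cycles of $W_a/W_{a'}$ modulo those coming from $W_a$ are identified with $\ker\lambda_a$. So the pair contributes
\[
y_{a'}+\tfrac12\bigl(y_a+h_a+\eps(a)s_a\bigr)-\tfrac12\bigl(y_{a'}+h_{a'}-\eps(a')s_{a'}\bigr)+\dim\ker\lambda_a .
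\]
Since $V$ is balanced, the sum of $\eps(a)s_a$ over all basis vectors is zero. Adding the contributions, we get
\[
2\rho_0(x)=\sum_{a\in\Sigma}h_a+\sum_{(a,a')}\bigl(\dim\ker\lambda_a+\dim\operatorname{coker}\lambda_a\bigr).
\]

For $a\in\Sigma$ and either choice of sign, $h_a$ is at least the number of $b\in\Sigma'$ of that sign with $a\prec b$. This accounts for the first two terms of the statement.

Next, $\dim\operatorname{coker}\lambda_a$ is at least the number of $b\in\Sigma'$ such that
\begin{equation}\label{eq-cut}
a\prec b,\qquad a'\not\prec b,\qquad \eps(a)=-\eps(b).
\end{equation}
Fix $b$. The signs of all basis vectors $a\prec b$ sum to zero, and a pair with $a,a'\prec b$ contributes zero to this sum. So the number of pairs satisfying \eqref{eq-cut} is at least $\sum_{a\in\Sigma,\,a\prec b}w_{ab}$. This accounts for the third term.
\end{proof}

The positivity of $\rho_k$ is enough for Theorem \ref{intro-1}. For Theorem \ref{intro-2} we need the following sharper consequence.

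\begin{lemma}\label{lem-sharp}
Suppose that $V=V'$, and that $\ell>0$ is not a difference of two phases of $V$. Let $\Sigma$ be a cohomology basis, and put $h=h^0(V)$. Then $\rho_1(-\ell)+\rho_0(\ell)\geq h^2$. Moreover, for each $o\in\Sigma$,
\[
\rho_1(-\ell)+\rho_0(\ell)\geq h^2+\Delta(o),\qquad\text{where }\ \Delta(o)=-\sum_{|\phi(b)-\phi(o)|<\ell}\eps(o)\eps(b).
\]
\end{lemma}

\begin{proof}
All sums run over $\Sigma$. Put
\[
p_a=\sum_{\phi(b)>\phi(a)+\ell}\eps(a)\eps(b),\qquad q_a=\sum_{\phi(b)<\phi(a)-\ell}\eps(a)\eps(b),
\]
and set $P=\sum(p_a)_+$, $Q=\sum(q_a)_+$ and $D=\sum p_a=\sum q_a$. Since the signs sum to zero, we have $\Delta(o)=p_o+q_o$.

Apply Lemma \ref{lem-rho} with $(k,x)=(0,\ell)$ and with $(k,x)=(1,-\ell)$. In both cases the last two terms add up to $P+Q$. Let $I^\pm$ be the number of pairs with $\phi(b)-\phi(a)>\ell$ and $\eps(a)\eps(b)=\pm1$. The first term is $I^-$ in the first case and $2h^2-I^+$ in the second. As $I^+-I^-=D$, we get
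\[
\rho_1(-\ell)+\rho_0(\ell)\geq h^2+P+Q-D/2 .
\]
We have $P,Q\geq D_+$. This gives the first assertion, and also the second one if $p_o\leq0$ or $q_o\leq0$. So assume $p_o,q_o>0$. It suffices to prove
\begin{equation}\label{eq-D}
D\leq(P-p_o)+(Q-q_o).
\end{equation}

For each $a\in\Sigma$, place a symbol $a^-$ at $\phi(a)$ and a symbol $a^+$ at $\phi(a)+\ell$. Order the symbols by position, breaking ties arbitrarily. Then $D$ is the sum of $\eps(a)\eps(b)$ over the pairs for which $a^+$ precedes $b^-$. Cut the sequence at some place between $o^-$ and $o^+$. Let $\alpha$ be the sum of the $\eps(a)$ with $a^+$ before the cut, and $\beta$ the sum of the $\eps(b)$ with $b^-$ after the cut. By inclusion and exclusion,
\[
D=\sum_{a^+\text{ before}}p_a+\sum_{b^-\text{ after}}q_b-\alpha\beta ,
\]
and $o$ occurs in neither sum. Thus \eqref{eq-D} holds if we can choose the cut with $\alpha\beta\geq0$.

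Immediately after $o^-$ we have $\eps(o)\alpha=q_o>0$, and immediately before $o^+$ we have $\eps(o)\beta=p_o>0$. Take the first cut in this range with $\eps(o)\beta\geq0$. If it is the one immediately after $o^-$, then $\alpha\beta\geq0$. Otherwise $\beta=0$, because $\beta$ changes by at most one at each step.
\end{proof}

\subsection{The main inequality}

Let $E,F\in\Ku(X)$ have HN factors $E_i$ and $F_j$, and put $t_{ij}=\phi(F_j)-\phi(E_i)$. Represent $E$ and $F$ by twisted complexes on their HN factors, with twisting differentials which strictly raise the phase. For $z\in\RR$, the components with $t_{ij}\geq z$ form a subcomplex
\[
C_z\subset\RHom(E,F).
\]
It has a finite filtration whose graded pieces are sums of the $\RHom(E_i,F_j)$ with $t_{ij}\geq z$.

Now apply $V_\nu$, and replace each $V_\nu E_i$ and $V_\nu F_j$ by its cohomology using homological perturbation. This presents $V_\nu E$ and $V_\nu F$ as balanced complexes. In what follows, $T_z$, $N_z$ and $\rho_k(z)$ denote the sums over $\nu$ of the corresponding data for these pairs. The functors $V_\nu$ give a filtered map $C_z\to T_z$.

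\begin{proposition}\label{prop-morse}
Let $d-3<x\leq0$ and $\max(0,d-2)<y\leq1$. Then the maps $H^1(C_x)\to\Ext^1(E,F)$ and $H^0(C_y)\to\Hom(E,F)$ are injective, and
\[
h^1(C_x)-\bigl(\hom(E,F)-h^0(C_y)\bigr)\geq\rho_1(x)+\rho_0(y)-\sum_{x\leq t_{ij}<y}\chi(E_i,F_j).
\]
\end{proposition}

\begin{proof}
We have $\Ext^k(E_i,F_j)=0$ if $k+t_{ij}<0$. So $\RHom(E,F)/C_x$ has cohomology only in degrees $\geq1$, and $\RHom(E,F)/C_y$ only in degrees $\geq0$. This gives the two injections. It also gives $H^0(C_x)=\Hom(E,F)$, and $H^k(C_y)=H^k(C_x)$ for $k<0$. Hence the left-hand side of the inequality equals
\begin{equation}\label{eq-lhs}
\chi^{\leq0}(C_y)-\chi^{\leq1}(C_x).
\end{equation}

Put $G(z)=\sum_{t_{ij}\geq z}\chi(E_i,F_j)$, and let $N\gg0$ be even. By Lemma \ref{lem-node}(4), the first page of the spectral sequence of $C_z$ has $\chi^{\leq N}$ equal to $G(z)+N_z$. To obtain $\chi^{\leq N}(C_z)$, we subtract the total rank of all differentials from degree $N$ to degree $N+1$. By Lemma \ref{lem-node}(3), the fiber of $\RHom(E_i,F_j)\to T(E_i,F_j)$ has cohomology only in degrees $\leq d-t_{ij}$. So the spectral sequences of $C_z$ and $T_z$ agree in large degrees, and this total rank is $\rk(\partial|_{T^0_z})$. Thus
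\[
\chi^{\leq N}(C_z)=G(z)+\rho_0(z).
\]

The fiber of $C_z\to T_z$ has cohomology only in degrees $\leq d-z$, and $h^k(T_z)=\rho_0(z)+\rho_1(z)$ for every $k$. For $z=x$ we have $d-z<3$. Hence $h^k(C_x)=h^k(T_x)$ for $k\geq3$, and $h^2(C_x)\geq h^2(T_x)$. It follows that
\[
\chi^{\leq1}(C_x)\leq G(x)-\rho_1(x).
\]
For $z=y$ we have $d-z<2$. Hence $h^k(C_y)=h^k(T_y)$ for $k\geq2$, and $h^1(C_y)\geq h^1(T_y)$. It follows that
\[
\chi^{\leq0}(C_y)\geq G(y)+\rho_0(y).
\]
Substituting these two bounds in \eqref{eq-lhs} finishes the proof.
\end{proof}

\begin{corollary}\label{cor-hom}
For all $E,F\in\Ku(X)$, we have
\[
\hom(E,F)\geq\sum_{c<t_{ij}<c+1}\chi(E_i,F_j),
\]
and every summand is positive. In particular, $\Ext^1(E,E)\neq0$ for $E\neq0$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop-morse} to $E$ and $F[-1]$ with $x=c-1$ and $y=c$. Then use $\rho_k\geq0$ and \eqref{eq-chi}.
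\end{proof}

\section{A classification of stability conditions}\label{sec-main}

We first show that $\sigma_0$ has enough semistable objects.

\begin{lemma}\label{lem-dense}
No bounded t-structure on $\Ku(X)$ has a heart of finite length. The phases of the $\sigma_0$-semistable objects are dense in $\RR$.
\end{lemma}

\begin{proof}
Suppose that a heart $\cA$ has finite length. By Takeuchi's theorem \cite[Theorem 1.9.15]{EGNO}, there is an exact faithful functor $\omega$ from $\cA$ to finite-dimensional vector spaces. Then $G\mapsto\omega(H^0_\cA(\pi_*G))$ is a homological functor of finite type on $\tKu(X)$. This category is admissible in the derived category of a smooth projective variety, so it is saturated \cite{BVdB}. Hence the functor is $\Hom(\widetilde P,-)$ for some object $\widetilde P$.

The object $\widetilde P$ is left orthogonal to $\cN$. So $P=\pi_*\widetilde P$ satisfies $\Hom(P,E)=\omega(H^0_\cA(E))$ for all $E\in\Ku(X)$. It follows that $P\neq0$ and that $H^k_\cA(P)=0$ for $k>0$. But then $\Ext^1(P,P)=\omega(H^1_\cA(P))=0$, contrary to Corollary \ref{cor-hom}.

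Suppose that a neighborhood of $\theta$ contains no phase. As $Z(\Lambda)$ is discrete, the additive function $\Im(e^{-i\pi\theta}Z)$ is then bounded below by a positive constant on non-zero objects of $\cP((\theta,\theta+1])$. So this heart has finite length, which is impossible.
\end{proof}

\subsection{Proof of the first main theorem}

\begin{theorem}\label{thm-t}
Let $(\cU,\cV)$ be a t-structure on $\Ku(X)$ with $\cU,\cV\neq0$. Then there is $\theta\in\RR$ such that
\[
\cP(>\theta+c)\subset\cU\subset\cP(\geq\theta),\qquad\cP(<\theta)\subset\cV\subset\cP(\leq\theta+c).
\]
\end{theorem}

\begin{proof}
Let $I_\cU$ and $I_\cV$ be the sets of phases of objects of $\cU$ and of $\cV$. By Corollary \ref{cor-hom}, no $\alpha\in I_\cU$ and $\beta\in I_\cV$ satisfy $c<\beta-\alpha<c+1$. Since $I_\cV-1\subset I_\cV$, we obtain
\begin{equation}\label{eq-discrete}
\alpha\in I_\cU,\quad \beta\in I_\cV,\quad \beta-\alpha>c\quad\Longrightarrow\quad\beta-\alpha\in c+\ZZ.
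\end{equation}
We claim that $\beta-\alpha>c$ never occurs. Otherwise, after a shift, we may assume $\beta=\alpha+c+1$. By Lemma \ref{lem-dense}, there is a semistable object $G$ of phase $\psi\in(\alpha+c,\alpha+1)$. Consider its truncation triangle $A\to G\to B$, with $A\in\cU$ and $B\in\cV$.

By \eqref{eq-discrete} we have $G\notin\cV$, so the map $A\to G$ is non-zero. Thus the smallest phase $\alpha'$ of $A$ is at most $\psi$. Then $\beta-\alpha'>c$, so $\alpha'\in\alpha+\ZZ$ and $\alpha'\leq\alpha$. The object $B$ is an extension of $A[1]$ by $G$, so its phases are at least $\min(\psi,\alpha'+1)>\alpha'+c$. By \eqref{eq-discrete}, they are at least $\alpha'+c+1$. But $A$ is an extension of $G$ by $B[-1]$, so all its phases are at least $\alpha'+c$. This contradicts the definition of $\alpha'$, and proves the claim.

Hence $\theta=\inf I_\cU$ is finite, $\cU\subset\cP(\geq\theta)$ and $\cV\subset\cP(\leq\theta+c)$. The other two inclusions follow by taking orthogonals.
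\end{proof}

When the heart is compatible with a numerical function, the interval $[\theta,\theta+c]$ shrinks to a point.

\begin{lemma}\label{lem-half}
Let $(\cU,\cV)$ be a bounded t-structure on $\Ku(X)$ with heart $\cA$. Let $f\colon\Lambda_\RR\to\RR$ be a non-zero linear form which is non-negative on $\cA$. Then there is $\psi\in\RR$ such that $f$ is a positive multiple of $\Im(e^{-i\pi\psi}Z)$ and
\[
\cP(>\psi)\subset\cU\subset\cP(\geq\psi).
\]
\end{lemma}

\begin{proof}
Take $\theta$ as in Theorem \ref{thm-t}. The heart contains $\cP((\theta+c,\theta+1))$. By Lemma \ref{lem-dense}, $f$ is therefore a positive multiple of $\Im(e^{-i\pi\psi}Z)$ for some $\psi\in[\theta,\theta+c]$.

Let $G$ be semistable of phase $\phi$, with truncation triangle $A\to G\to B$. Suppose $\phi<\psi$. We have $B[-1]\in\cP(<\theta)$, so the phases of $A$ lie in $[\theta,\phi]$. Thus $A\in\cA$, and $f(A)<0$ unless $A=0$. Hence $G\in\cV$.

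Suppose $\phi>\psi$. We have $A[1]\in\cP(>\theta+c)$, so the phases of $B$ lie in $[\phi,\theta+c]$. Thus $B[1]\in\cA$, and $f(B[1])<0$ unless $B=0$. Hence $G\in\cU$.
\end{proof}

\begin{theorem}\label{thm-stab}
Every stability condition on $\Ku(X)$ is Serre-invariant, and
\[
\Stab(\Ku(X))=\sigma_0\cdot\GL\cong\CC\times\mathbb H .
\]
\end{theorem}

\begin{proof}
Let $(\cP',Z')$ be a stability condition. Suppose first that the image of $Z'$ lies in a real line. Then all non-zero objects of the heart are semistable of the same phase. By the support property the heart has finite length, contrary to Lemma \ref{lem-dense}. So $Z'\colon\Lambda_\RR\to\CC$ is an isomorphism.

For $t\in\RR$, apply Lemma \ref{lem-half} to the aisle $\cP'(>t)$ and the form $\Im(e^{-i\pi t}Z')$. We obtain a number $\psi(t)$ with
\begin{equation}\label{eq-psi}
\cP(>\psi(t))\subset\cP'(>t)\subset\cP(\geq\psi(t)).
\end{equation}
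By Lemma \ref{lem-dense}, the function $\psi$ is non-decreasing and satisfies $\psi(t+1)=\psi(t)+1$. The linear map $g=Z\circ Z'^{-1}$ takes the half-plane with phases $[t,t+1]$ to the one with phases $[\psi(t),\psi(t)+1]$. So $\psi$ induces a homeomorphism of $\RR/2\ZZ$. As its jumps are at most $1$, the function $\psi$ is an increasing homeomorphism of $\RR$. Hence $g$ preserves orientation, and $(\psi,g)\in\GL$.

By \eqref{eq-psi} and continuity, $\cP'(t)\subset\cP(\psi(t))$ for all $t$. An inclusion of slicings is an equality, so $(\cP',Z')=\sigma_0\cdot(\psi,g)$. The orbit of $\sigma_0$ is free because $Z$ is an isomorphism. It consists of Serre-invariant stability conditions because $\sigma_0$ is one.
\end{proof}

\subsection{Categorical resolutions and genus four}

We now assume that $X$ is singular, and show that no t-structure can break $K_\nu$ into numerically non-trivial pieces.

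\begin{theorem}\label{thm-K}
For every t-structure on $\tKu(X)$, the truncations of each $K_\nu$ lie in $\cN$.
\end{theorem}

\begin{proof}
We treat $K_1$. Let $A\to K_1\to B$ be its truncation triangle, and put $A'=B[-1]$. Then
\begin{equation}\label{eq-vanish}
\Ext^k(A,A')=0\qquad\text{for }k\leq1.
\end{equation}
The map $A'\to A$ identifies $\pi_*A'$ with $E=\pi_*A$. We suppose that $E\neq0$, and derive a contradiction.

Choose $\ell$ with $\max(0,d-2)<\ell<\frac12$ which is not a difference of two phases of $E$. Since $d<\frac52$, this is possible, and $-\ell>d-3$. We will apply Proposition \ref{prop-morse} to the pair $(E,E)$ with $x=-\ell$ and $y=\ell$. Write $n_\nu=n_\nu(E)$.

\textbf{Step 1.} \emph{Choice of bases.} Let $\Gamma_\nu$ and $\Gamma'_\nu$ be the images of $H^*L_\nu(A)$ and $H^*L_\nu(A')$ in the $\CC[u^{\pm1}]$-module $H^*(V_\nu E)$. The triangle $A'\to A\to K_1$ shows that $\Gamma_\nu'=\Gamma_\nu$ for $\nu\neq1$, and that $\Gamma_1'\subset\Gamma_1$ has codimension at most one.

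Identify the cohomology groups of the same parity by means of $u$. In each parity, the graded pieces of $\Gamma_\nu$ and $\Gamma'_\nu$ then form a single flag, since $u\Gamma_\nu\subset\Gamma'_\nu\subset\Gamma_\nu$. Any two flags in a vector space have a common adapted basis. So we can choose a cohomology basis $\Sigma_\nu$ of the balanced complex $V_\nu E$ with the following property. The module $\Gamma_\nu$ is freely generated by the $a\in\Sigma_\nu$ placed in degrees $e(a)$, and $\Gamma'_\nu$ by the same vectors placed in degrees $e'(a)$. We have $e'(a)=e(a)$, with at most one exception $o\in\Sigma_1$, for which $e'(o)=e(o)-2$. Put $\Delta=\Delta(o)$ if $o$ exists, and $\Delta=0$ otherwise.

\textbf{Step 2.} \emph{An upper bound.} Apply Lemma \ref{lem-node}(2) to the free summands of $A$ and $A'$. The space $J^k$ has a basis formed by the elementary maps $a\mapsto b$, with $a,b$ in the same $\Sigma_\nu$, such that
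\[
e'(b)-e(a)\equiv k\pmod 2\qquad\text{and}\qquad e'(b)-e(a)<k.
\]
The image of $H^k(C_z)$ in $J^k$ lies in the span of those with $\phi(b)-\phi(a)\geq z$. By \eqref{eq-vanish}, the map $\Ext^1(E,E)\to J^1$ is injective and the map $\Hom(E,E)\to J^0$ is surjective. Therefore
\begin{align*}
h^1(C_{-\ell})&\leq\#\{(a,b):\eps(a)\neq\eps(b),\ e'(b)<e(a),\ \phi(b)-\phi(a)>-\ell\},\\
\hom(E,E)-h^0(C_\ell)&\geq\#\{(a,b):\eps(a)=\eps(b),\ e'(b)<e(a),\ \phi(b)-\phi(a)<\ell\}.
\end{align*}

Call $a\in\Sigma_1$ \emph{close} if $o$ exists and $|\phi(a)-\phi(o)|<\ell$. There are $\sum n_\nu^2$ unordered pairs of opposite sign. Such a pair can occur in the first set in both orders only if it consists of $o$ and a close element. So the size of the first set is at most $\sum n_\nu^2$ plus the number of close elements of sign $-\eps(o)$.

Each close element $a$ of sign $\eps(o)$ gives its own member of the second set: this is $(a,o)$ if $e(a)\geq e(o)$, and $(o,a)$ otherwise. We conclude that
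\begin{equation}\label{eq-upper}
h^1(C_{-\ell})-\bigl(\hom(E,E)-h^0(C_\ell)\bigr)\leq\sum_\nu n_\nu^2+\Delta .
\end{equation}

\textbf{Step 3.} \emph{A lower bound.} Lemma \ref{lem-sharp}, applied at each node, gives
\[
\rho_1(-\ell)+\rho_0(\ell)\geq\sum_\nu n_\nu^2+\Delta.
\]
Symmetrizing \eqref{eq-chi} and using $\ell<\frac12$ and $E\neq0$, we also find
\[
-\sum_{|t_{ij}|<\ell}\chi(E_i,E_j)=\sin(\pi c)\sum_{|t_{ij}|<\ell}|Z(E_i)|\,|Z(E_j)|\cos(\pi t_{ij})>0 .
\]
By Proposition \ref{prop-morse}, the left-hand side of \eqref{eq-upper} is then strictly larger than the right-hand side. This contradiction shows that $E=0$, that is, $A,B\in\cN$.
\end{proof}

\begin{corollary}\label{cor-empty}
If $X$ is singular, then $\Stab(\tKu(X))=\varnothing$. In particular, $\Stab(\cA_Y)=\varnothing$ for every smooth prime Fano threefold $Y$ of genus $4$ lying on a smooth quadric.
\end{corollary}

\begin{proof}
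Suppose that $\tKu(X)$ has a stability condition $\sigma$. The first HN factor of $K_1$ with respect to $\sigma$ is a truncation of $K_1$, so it lies in $\cN$ by Theorem \ref{thm-K}. By Lemma \ref{lem-lattice} its central charge is zero, which is impossible for a semistable object. The second statement follows from Proposition \ref{prop-genus4}.
\end{proof}

\begin{remark}
This proof does not use the support property. For $\cA_Y$, the choice of lattice does not matter either. Indeed, $Y$ is a rationally connected threefold, so by \cite{BS} every numerically trivial class in $\mathrm K(Y)$ has an algebraically trivial multiple. Algebraically trivial classes form a divisible group. Hence every homomorphism from the direct summand $\mathrm K(\cA_Y)$ of $\mathrm K(Y)$ to a lattice of finite rank factors through $\Lambda$.
\end{remark}

The arguments above depend on the negative definiteness of the Euler form. It fails for the rank three components $\oh^\perp$ in genus $2$, $3$ and $5$, and we leave the following open.

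\begin{question}
Is the stability manifold of the Kuznetsov component of a smooth prime Fano threefold of genus $2$, $3$ or $5$ connected and contractible?
\end{question}

\end{document}
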